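\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Symp}{\mathbf{Sp}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\eu}{\mathcal{E}}
\newcommand{\Qe}{\QQ_\epsilon}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\ori}{or}

\begin{document}
\title{The range of the Euler number of flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flat vector bundle of even rank $n$ over a closed $n$-manifold $M$ has Euler number at most $2^{-n}\|M\|$, and Bucher--Monod proved that the constant cannot be lowered. We show that the bound is attained in every even dimension $n\geq4$, and that it is the only relation between the Euler number and the simplicial volume. For flat tangent bundles the sole further constraint is parity. The Euler class has norm $2^{-n}$ already over $\ZZ[1/2]$. Its norm drops by at least a third on reducible subgroups and equals $1/24$ on $\Symp_4(\RR)$.
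\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed manifold of even dimension $n$; our manifolds are smooth, oriented and, unless stated otherwise, connected. Denote by $\Eu(M)\subseteq\ZZ$ the set of Euler numbers of flat oriented vector bundles of rank $n$ over $M$. These numbers come from the Euler class $\eu\in\hh^n(\GL_n^+(\RR),\RR)$ of the discrete group $\GL_n^+(\RR)$. They are bounded by $\|\eu\|\cdot\|M\|$, where $\|M\|$ is the simplicial volume and the \textbf{norm} $\|\eu\|$ is the infimal sup-norm of a cocycle in the class.

\medskip

The work of Sullivan~\cite{Sul76}, Smillie, Gromov~\cite{Gro} and Ivanov--Turaev~\cite{IT} gives $\|\eu\|\leq2^{-n}$, and hence
\begin{equation}\label{eq:MW}
\Eu(M)\subseteq\big\{j\in\ZZ:|j|\leq2^{-n}\|M\|\big\}.
\end{equation}
Bucher and Monod~\cite{BM} proved that $\|\eu\|=2^{-n}$. In terms of manifolds, their theorem says that $2^{-n}$ is the supremum of the ratios $|j|/\|M\|$.

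\medskip

For surfaces much more is true, since Milnor~\cite{Mil} showed that~\eqref{eq:MW} is an equality of sets. In higher dimensions this fails for individual manifolds: on a product of two surfaces the ratio is at most $1/24$~\cite{Buc,BG}. To our knowledge, no manifold of dimension $n\geq4$ was known to reach the ratio $2^{-n}$. We obtain the following converse to~\eqref{eq:MW}.

\begin{thmintro}\label{thm:range}
Let $n\geq4$ be even. Let $s$ be a non-negative rational number, or the simplicial volume of any closed $n$-manifold $N$.

Then there is a closed $n$-manifold $M$ with
$$\|M\|=s\qquad\text{and}\qquad\Eu(M)=\big\{j\in\ZZ:|j|\leq2^{-n}s\big\}.$$
In the second case, $M$ can be chosen to admit a map of degree one to $N$.
\end{thmintro}

In particular, some closed $n$-manifold has simplicial volume exactly $2^n$ and carries a flat bundle of Euler number one, just as the surface of genus two does for $n=2$. The theorem also shows that every non-negative rational number is a simplicial volume in every even dimension $n\geq4$. Heuer and L\"oh~\cite{HL} proved this for $n=4$, and proved that simplicial volumes are dense in $\RR_{\geq0}$ in all higher dimensions.

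\medskip

Smillie~\cite{Smi} discovered closed manifolds with flat tangent bundle and non-zero Euler characteristic. The possible invariants of such manifolds can be determined as well.

\begin{thmintro}\label{thm:tangent}
Let $n$ and $s$ be as in Theorem~\ref{thm:range} and let $j\in\ZZ$. There is a closed $n$-manifold $M$ with flat tangent bundle, $\|M\|=s$ and $\chi(M)=j$ if and only if $j$ is even and $|j|\leq2^{-n}s$.
\end{thmintro}

\noindent
(The flat connection is allowed to have torsion.)

\medskip

Two problems separate these statements from the value of the norm.

\smallskip

\textbf{(i)}~\emph{Attain the supremum on an integral homology class of Euler number one in a finitely presented group.}

\smallskip

\textbf{(ii)}~\emph{Combine several homology classes without adding up their norms.}

\medskip

For~(i) we start from the simplex of flags on which Bucher and Monod showed that all equivariant coboundaries vanish. Their argument uses reflections in $\GL_n(\ZZ)$. That group cannot solve~(i), because $\eu$ vanishes on $\SL_n(\ZZ)$ by a theorem of Sullivan~\cite{Sul75}. It turns out that inverting a single prime makes the simplex lift to a homology class of the group (Section~\ref{sec:simplex}).

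\begin{thmintro}\label{thm:ring}
Let $n\geq 2$ be even and let $R\neq\ZZ$ be a subring of $\QQ$. The restriction of $\eu$ to $\GL_n^+(R)$ has norm $2^{-n}$. Moreover, there is $x\in\hh_n(\GL_n^+(R),\QQ)$ with $\|x\|=1$ and $\langle\eu,x\rangle=2^{-n}$.
\end{thmintro}

In Section~\ref{sec:one} we replace this rational class by the fundamental class of a product of surfaces. Problem~(ii) is solved in Section~\ref{sec:products}: a sum of classes coming from the factors of a direct product has as norm the \emph{maximum} of their norms. The manifolds are then obtained by surgery.

\medskip

Finally, we examine which holonomy groups can come close to the bound. The question is analogous to the study of tight homomorphisms in degree two~\cite{BIW}.

\begin{thmintro}\label{thm:gap}
Let $n\geq4$ be even and let $\Lambda<\GL_n^+(\RR)$. Then $\|\eu|_\Lambda\|\leq\frac23\,2^{-n}$ in each of the following cases:
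\begin{enumerate}
\item a finite index subgroup of $\Lambda$ preserves a proper non-zero subspace of $\RR^n$;
\item $n=4$ and the Zariski closure of $\Lambda$ does not contain $\SL_4(\RR)$.
\end{enumerate}
The restriction of $\eu$ to $\Symp_4(\RR)$ has norm exactly $1/24$.
\end{thmintro}

The value $1/24$ was found by Bucher~\cite{Buc} for $\GL_2^+(\RR)\times\GL_2^+(\RR)$, and we follow her idea of alternating a cup product. We do not know whether equality in the bound forces Zariski density when $n\geq6$. Nor do we know whether equality can occur, with non-zero Euler number, for an aspherical manifold of dimension $n\geq4$.

\section{General notation}

Throughout, $n$ is even and all groups are discrete. Let $\epsilon$ be the sign of the determinant, $\GL_n^+$ its kernel, and $\Qe$, $\RR_\epsilon$ the corresponding modules. Since $\eu$ changes sign with the orientation, it is the restriction of a unique class in $\hh^n(\GL_n(\RR),\RR_\epsilon)$, which we also call $\eu$. The $\ell^1$-semi-norm of a homology class $x$ is written $\|x\|$ and is always computed with real coefficients.

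We use the following standard facts, for which see~\cite{Gro,Fri}. Here $\eta\colon\Gamma\to\{\pm1\}$ is any character of a group $\Gamma$.

\medskip

\textbf{(a)} A non-empty $\Gamma$-set $X$ gives a resolution $C_q(X)=\QQ[X^{q+1}]$ of $\QQ$. All orbit maps $\Gamma\to X$ induce the same homomorphism
$$\lambda\colon\hh_\bu(\Gamma,\QQ_\eta)\longrightarrow\hh_\bu\big((C_\bu(X)\otimes\QQ_\eta)_\Gamma\big).$$
Dually, an equivariant cocycle on $X$ defines a class of $\Gamma$ which does not depend on the base point. If all stabilisers are amenable, the bounded equivariant cochains on $X$ compute the bounded cohomology of $\Gamma$ isometrically. In that case, duality gives $\|x\|\leq|z|_1$ whenever the cycle $z$ represents $\lambda(x)$.

\smallskip

\textbf{(b)} The simplicial volume of a closed manifold $M$ is the semi-norm of the image of $[M]$ in the homology of $\pi_1(M)$.

\smallskip

\textbf{(c)} Let $\Lambda\lhd\Gamma$ have finite index and lie in the kernel of $\eta$. The transfer divided by the index does not increase semi-norms. Hence, if $x\in\hh_n(\Lambda,\RR)$ satisfies $g_*x=\eta(g)x$ for all $g\in\Gamma$, its image in $\hh_n(\Gamma,\RR_\eta)$ has semi-norm $\|x\|$. Likewise, restriction to a finite index subgroup preserves the norm of a cohomology class.

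\medskip

From~\cite[\S4 and \S8]{BM} we take the following result. A tuple of lines in an $n$-dimensional space is \textbf{generic} if any $n$ or fewer of them are independent.

\smallskip

\textbf{(d)} There is a $\GL_n(\RR)$-equivariant $n$-cocycle $A$ on the set of complete flags of $\RR^n$, with values in $[-1,1]\subseteq\RR_\epsilon$, which represents $\pm2^n\eu$. It takes the value $\pm1$ on $(F_0,\ldots,F_n)$ when the lines $F_0^1,\ldots,F_n^1$ are generic.

\section{The extremal simplex}\label{sec:simplex}

We begin with a vanishing criterion of the familiar ``centre kills'' type.

\begin{lem}\label{lem:kill}
Let $H=U\rtimes L$ be a subgroup of $\GL_n(\RR)$ with $\epsilon(U)=1$. Suppose that the centre of $L$ contains elements $z,t$ with the following properties: $\epsilon(z)=-1$, $\epsilon(t)=1$, and $U$ has a finite $t$-invariant central series on each quotient of which $t$ acts as multiplication by an integer $>1$.

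Then $\hh_q(H,\Qe)=0$ for all $q\geq0$.
\end{lem}

\begin{proof}
The rational homology of an abelian group $V$ is $\bigwedge^\bu(V\otimes\QQ)$. The Hochschild--Serre spectral sequences of the central series therefore show that, for $q>0$, the action of $t$ on $\hh_q(U,\Qe)$ is annihilated by a polynomial whose roots are integers $>1$. Thus $t-1$ is invertible on this module. On $\hh_0(U,\Qe)$, the operator $z-1=-2$ is invertible. A central element of $L$ acts trivially on the homology of $L$ with any coefficients. It follows that $\hh_p(L,\hh_q(U,\Qe))=0$ for all $p,q$, which proves the lemma.
\end{proof}

For the rest of this section, fix $m\geq2$ and set $R=\ZZ[1/m]$ and $G=\GL_n(R)$. Let $v_1,\ldots,v_n$ be the canonical basis and $v_0=-(v_1+\cdots+v_n)$. Indices are taken modulo $n+1$. Define complete flags $F_0,\ldots,F_n$ by
$$F_l^d=\langle v_l,v_{l+1},\ldots,v_{l+d-1}\rangle.$$
These are the flags of~\cite[\S5]{BM}. We attach a solvable group to every face of this simplex.

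Let $\varphi_j$ be the linear form with $\varphi_j(v_{j-1})=1$ and $\varphi_j(v_j)=-1$ which vanishes on the other $v_i$. Write $[i,j]$ for the cyclic interval $\{i,i+1,\ldots,j\}$. Given a proper subset $I$ of $\ZZ/(n+1)$, let $\mathfrak b_I$ be the $R$-span of the endomorphisms
$$v_{i-1}\otimes\varphi_j\qquad\text{with }[i,j]\subseteq I,$$
and let $B_I=G\cap(1+\mathfrak b_I)$. Thus $B_\varnothing=1$, and $B_I\subseteq B_{I'}$ if $I\subseteq I'$.

\begin{lem}\label{lem:faces}
The set $B_I$ is a group which fixes $F_l$ for every $l\notin I$. If $I\neq\varnothing$, then $\hh_q(B_I,\Qe)=0$ for all $q\geq0$.
\end{lem}

\begin{proof}
Let $l\notin I$ and order the indices as $l<l+1<\cdots<l+n$. If $[i,j]\subseteq I$, then $l<i\leq j$. The map $v_{i-1}\otimes\varphi_j$ sends $v_{j-1}$ and $v_j$ to $\pm v_{i-1}$ and kills the other vectors. It is therefore triangular in the basis $(v_l,\ldots,v_{l+n-1})$ and preserves $F_l$.

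We have $\varphi_j(v_{i-1})=0$ unless $i\in\{j,j+1\}$. Hence two generators belonging to different maximal intervals of $I$ have product zero. Let $[a,b]$ be a maximal interval, and for $i\leq j$ in it put
$$E_{ij}=v_{i-1}\otimes(\varphi_j+\cdots+\varphi_b).$$
These elements span $\mathfrak b_{[a,b]}$. The form $\varphi_j+\cdots+\varphi_b$ is $1$ on $v_{j-1}$, is $-1$ on $v_b$ and vanishes on the other $v_i$. As $b+1\notin I$, we get $E_{ij}E_{i'j'}=\delta_{ji'}E_{ij'}$.

Thus $\mathfrak b_I$ is a product of algebras of upper triangular matrices over $R$. Let $e$ be its unit. Each $E_{ii}$ has rank one, so for $u\in\mathfrak b_I$ the determinant of $1-e+u$ is the product of the diagonal entries of $u$. Consequently $u\mapsto1-e+u$ identifies $B_I$ with a product of groups of invertible upper triangular matrices over $R$, compatibly with determinants.

Now apply Lemma~\ref{lem:kill}, with $U$ the unipotent and $L$ the diagonal matrices. Take $t=\mathrm{diag}(m^r,\ldots,m^2,m)$ in each block of size $r$, and let $z$ have one entry $-1$ and all others~$1$.
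\end{proof}

\begin{prop}\label{prop:alpha}
There is $\alpha\in\hh_n(G,\Qe)$ with $\|\alpha\|=1$ and $\langle\eu,\alpha\rangle=2^{-n}$.
\end{prop}

\begin{proof}
For a non-empty set $S\subseteq\{0,\ldots,n\}$, write $B^S=B_I$ where $I$ is the complement of $S$. Define a complex of $G$-modules by
$$D_q=\bigoplus_{|S|=q+1}\QQ[G/B^S]\qquad(0\leq q\leq n).$$
Its boundary is the alternating sum of the projections $G/B^S\to G/B^{S\setminus\{l\}}$ for $l\in S$. Let $X$ be the set of complete flags of $\QQ^n$. By Lemma~\ref{lem:faces}, the rule $gB^S\mapsto(gF_l)_{l\in S}$ defines an equivariant chain map $D_\bu\to C_\bu(X)$. The augmentation of the free resolution $C_\bu(G)$ gives a commutative square
$$\begin{array}{ccc}
(C_\bu(G)\otimes D_\bu\otimes\Qe)_G&\longrightarrow&(C_\bu(G)\otimes C_\bu(X)\otimes\Qe)_G\\[1mm]
\downarrow&&\downarrow\\[1mm]
(D_\bu\otimes\Qe)_G&\longrightarrow&(C_\bu(X)\otimes\Qe)_G.
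\end{array}$$
Since $C_\bu(G)\otimes C_\bu(X)$ is again a free resolution of $\QQ$, the upper right complex computes $\hh_\bu(G,\Qe)$ and the right arrow induces $\lambda$.

By Shapiro's lemma, the homology of the upper left double complex in the direction of $C_\bu(G)$ is $\bigoplus_{|S|=q+1}\hh_p(B^S,\Qe)$. By Lemma~\ref{lem:faces}, this vanishes except for $(p,q)=(0,n)$, where it is $\QQ$. Hence the left arrow is a quasi-isomorphism, and the lower left complex is a single copy of $\QQ$ in degree $n$. Its generator is mapped to $(F_0,\ldots,F_n)$. Lifting the generator and applying the top arrow, we obtain $\alpha\in\hh_n(G,\Qe)$ such that $\lambda(\alpha)$ is represented by this one simplex.

Stabilisers of complete flags are solvable, so $\|\alpha\|\leq1$ by~(a). By~(d),
$$\langle\eu,\alpha\rangle=\pm2^{-n}A(F_0,\ldots,F_n)=\pm2^{-n}.$$
As $\|\eu\|\leq2^{-n}$, this forces $\|\alpha\|=1$. Finally, replace $\alpha$ by $-\alpha$ if necessary.
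\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
A subring of $\QQ$ other than $\ZZ$ contains some $\ZZ[1/m]$ with $m\geq2$. Take half the transfer of $\alpha$ to $\GL_n^+(\ZZ[1/m])$, and let $x$ be its image over the given ring. Then $\|x\|\leq1$ and $\langle\eu,x\rangle=2^{-n}$. Together with $\|\eu\|\leq2^{-n}$, this gives both statements.
\end{proof}

\section{A class of Euler number one}\label{sec:one}

Over the rational numbers, the class $\alpha$ is determined by its Euler number. We see this with the complex of generic tuples used in homological stability~\cite{Sus}; finer integral results are in~\cite{HT}.

\begin{prop}\label{prop:inj}
The linear form $\langle\eu,\cdot\rangle$ is injective on $\hh_n(\GL_n(\QQ),\Qe)$.
\end{prop}

\begin{proof}
The generic tuples of lines in $\QQ^n$ span a resolution of $\QQ$, since any cycle can be coned off by a line that avoids finitely many proper subspaces. The group $\GL_n(\QQ)$ is transitive on generic $(q+1)$-tuples for $q\leq n$.

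For $q<n$ the stabiliser is $U\rtimes L$, where $L=(\QQ^*)^{q+1}\times\GL_{n-q-1}(\QQ)$ and $U$ is the additive group of $(q+1)\times(n-q-1)$ matrices. It has no homology with coefficients in $\Qe$: apply Lemma~\ref{lem:kill} to $t=(2,\ldots,2;\mathrm{Id})$ and $z=(-1,1,\ldots,1;\mathrm{Id})$.

In the spectral sequence of the action~\cite[Ch.~VII]{Bro}, the only remaining term of total degree $n$ is the $\hh_0$ of the stabiliser for $q=n$. Thus $\hh_n(\GL_n(\QQ),\Qe)$ has dimension at most one. The Euler class is non-zero on it by Proposition~\ref{prop:alpha}.
\end{proof}

Next we choose a symmetric version of Milnor's bundle. The matrices
$$a=\begin{pmatrix}2&0\\0&1/2\end{pmatrix},\qquad b=\begin{pmatrix}1&1\\2&3\end{pmatrix}$$
have a commutator of trace $-5/2<-2$. They therefore generate the holonomy of a hyperbolic one-holed torus with geodesic boundary~\cite{Gol}. The eigenvalues of $[a,b]$ are $-2$ and $-1/2$. Let $r\in\GL_2(\QQ)$ act by $1$ and $-1$ on its two eigenlines. On the hyperbolic plane, $r$ is the reflection in the axis of $[a,b]$.

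The double of the one-holed torus is a surface $\Sigma$ of genus two. The matrices $a,b,rar,rbr$ define a lift $\pi_1(\Sigma)\to\SL_2(\QQ)$ of its hyperbolic holonomy. This lift has Euler number one for a suitable orientation~\cite{Mil}. Conjugating it by $r$ amounts to composing it with the orientation-reversing involution of the double.

Set $P=\Sigma^{n/2}$ and consider the block diagonal representation $\pi_1(P)\to\SL_n(\QQ)$. We denote by $\gamma$ the image of $[P]$ in the integral homology of any group containing the image of this representation. With $\hat r=\mathrm{diag}(r,\mathrm{Id}_{n-2})$ we have
\begin{equation}\label{eq:gamma}
\langle\eu,\gamma\rangle=1,\qquad\hat r_*\gamma=-\gamma,\qquad\det\hat r=-1,
\end{equation}
the second equality holding in any such group normalised by $\hat r$.

\begin{cor}\label{cor:gamma}
For every sufficiently divisible $m$, the group $\Gamma=\GL_n^+(\ZZ[1/m])$ is finitely presented and $\gamma\in\hh_n(\Gamma,\ZZ)$ has semi-norm $2^n$.
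\end{cor}

\begin{proof}
Choose $m_0\geq2$ such that $a,b,r$ are defined over $\ZZ[1/m_0]$. In $\hh_n(\GL_n(\ZZ[1/m_0]),\Qe)$, the image of $\gamma$ and the class $2^n\alpha$ have the same Euler number. By Proposition~\ref{prop:inj} they agree in $\GL_n(\QQ)$. Homology commutes with directed unions, so they agree in $\GL_n(\ZZ[1/m])$ for all sufficiently divisible $m$. There, the image of $\gamma$ has semi-norm at most $2^n$.

By~\eqref{eq:gamma} and~(c), the same bound holds in $\Gamma$. The opposite inequality follows from $\langle\eu,\gamma\rangle=1$. Finally, $\Gamma$ is an extension of a finitely generated abelian group by $\SL_n(\ZZ[1/m])$, which is finitely presented~\cite{BS}.
\end{proof}

\section{Products and the semi-norm}\label{sec:products}

Given classes $x_i\in\hh_n(\Gamma_i,\RR)$ with $n>0$, let $x_1\oplus\cdots\oplus x_d$ be the sum of their images in $\hh_n(\Gamma_1\times\cdots\times\Gamma_d,\RR)$. The next two statements have well-known analogues for stable commutator length.

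\begin{prop}\label{prop:max}
We have $\|x_1\oplus\cdots\oplus x_d\|=\max_i\|x_i\|$.
\end{prop}

\begin{proof}
The projections give the lower bound. For the upper bound we can assume that $d=2$ and that $x_1,x_2\neq0$. We use homogeneous chains, so that an $n$-simplex of $\Gamma_i$ is an orbit in $\Gamma_i^{n+1}$. An $n$-simplex of the product is then a pair $(\sigma,\tau)$ of $n$-simplices. Extend this pairing bilinearly to chains, and let $d_k$ denote the face maps.

Alternation preserves homology classes and does not increase norms. We may therefore compute $\|x_i\|$ with alternating cycles $z_i$. For such a cycle, $d_kz_i=(-1)^kd_0z_i$ and thus $0=\partial z_i=(n+1)d_0z_i$. Hence \emph{each} $d_kz_i$ vanishes. Moreover, the positive and the negative coefficients of $z_i$ each carry half of its norm.

We claim that $(z_1,\tau)$ is a cycle representing $x_1\oplus0$ for every simplex $\tau$. Indeed, choose a representative $(h_0,\ldots,h_n)$ of $\tau$ and consider the prism
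$$K_\tau(g_0,\ldots,g_n)=\sum_{k=0}^n(-1)^k\big((g_0,h_0),\ldots,(g_k,h_k),(g_k,1),\ldots,(g_n,1)\big).$$
Writing $\mathbf 1$ for the constant simplex, we have
$$\partial K_\tau(z_1)=(z_1,\mathbf 1)-(z_1,\tau)-\sum_k(-1)^kK_{d_k\tau}(d_kz_1)=(z_1,\mathbf 1)-(z_1,\tau).$$
This proves the claim. The same holds with the factors exchanged.

Let $L_i=|z_i|_1$ and let $w_i$ be the chain with coefficients $|z_i(\sigma)|/L_i$. These coefficients add up to one, so $y=(z_1,w_2)+(w_1,z_2)$ represents $x_1\oplus x_2$. The coefficient of $(\sigma,\tau)$ in $y$ is
$$w_1(\sigma)\,w_2(\tau)\,\big(L_1\operatorname{sign}z_1(\sigma)+L_2\operatorname{sign}z_2(\tau)\big).$$
Each of the four pairs of signs has total weight $1/4$. Therefore
$$|y|_1=\tfrac12(L_1+L_2)+\tfrac12|L_1-L_2|=\max(L_1,L_2).$$
Take the infimum over $z_1$ and $z_2$.
\end{proof}

\begin{cor}\label{cor:wreath}
Let $\Lambda$ be a group and $x\in\hh_n(\Lambda,\RR)$. Embed $\Lambda$ as the first factor of $\Lambda\wr\ZZ/d=\Lambda^d\rtimes\ZZ/d$. Then the image of $x$ has semi-norm $\|x\|/d$.
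\end{cor}

\begin{proof}
The class $x\oplus\cdots\oplus x$ of $\Lambda^d$ is invariant under $\ZZ/d$ and has semi-norm $\|x\|$. By~(c), so does its image in the wreath product. Since the factors are conjugate, that image is $d$ times the image of $x$.
\end{proof}

\section{Closed manifolds}\label{sec:manifolds}

We recall the first two steps of surgery below the middle dimension; see~\cite{Kre}, and~\cite{HL} for their use with simplicial volume.

\begin{lem}\label{lem:surgery}
Let $X$ be a connected CW-complex with finitely presented fundamental group. Let $f\colon Q\to X$ be a map from a closed, possibly disconnected manifold of dimension $n\geq4$. Then there are a closed $n$-manifold $M$ and a map $g\colon M\to X$ such that $g_*[M]=f_*[Q]$ and $g$ is an isomorphism on fundamental groups.

If $TQ$ is stably isomorphic to $f^*\xi$ for an oriented vector bundle $\xi$ over $X$, we can arrange that $TM$ is stably isomorphic to $g^*\xi$.
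\end{lem}

\begin{proof}
Surgeries on $0$-spheres make the manifold connected and the map surjective on $\pi_1$. The kernel is then normally generated by finitely many disjoint embedded circles, which have trivial normal bundles. Since $n\geq4$, surgery on them kills exactly this kernel. The map extends over the trace of each surgery, so the homology class is unchanged. An oriented stable isomorphism extends as well for a suitable choice of framings, because $\pi_1(\SO_{n-1})\to\pi_1(\SO)$ is onto.
\end{proof}

From now on, $\Gamma$ and $\gamma$ are as in Corollary~\ref{cor:gamma}.

\begin{lem}\label{lem:s}
Let $s$ be as in Theorem~\ref{thm:range}. There are a finitely presented group $W$ and a class $y\in\hh_n(W,\ZZ)$ with $\|y\|=s$ which is represented by a closed, possibly disconnected, stably parallelisable manifold.
\end{lem}

\begin{proof}
If $s=u/d$ with integers $u\geq0$ and $d\geq1$, take $W=\Gamma\wr\ZZ/(2^nd)$ and let $y$ be the image of $u\gamma$. It is represented by $u$ copies of $P$.

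If $s=\|N\|$, recall that framed bordism and homology agree rationally. Thus a stably parallelisable manifold maps to $N$ with some degree $d\geq1$. Take $W=\pi_1(N)\wr\ZZ/d$ and let $y$ be the image of $d[N]$. In both cases $\|y\|=s$ by Corollary~\ref{cor:wreath}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
If $s$ is given as $\|N\|$, set $(X_0,y)=(N,[N])$. Otherwise set $X_0=BW$, with $W$ and $y$ as in Lemma~\ref{lem:s}. Let $k=\lfloor2^{-n}s\rfloor$. The class
$$y\oplus\gamma\oplus2\gamma\oplus\cdots\oplus k\gamma\qquad\text{of}\qquad X=X_0\times(B\Gamma)^k$$
is represented by a disjoint union of closed manifolds. Let $M\to X$ be given by Lemma~\ref{lem:surgery}. By~(b) and Proposition~\ref{prop:max},
$$\|M\|=\max(s,2^nk)=s.$$
The projection to the $j$-th copy of $B\Gamma$ sends $[M]$ to $j\gamma$, and so defines a flat bundle with Euler number $j$. Reversing its orientation gives $-j$, and the trivial bundle gives $0$. No other value occurs, by~\eqref{eq:MW}. When $X_0=N$, the projection $M\to N$ has degree one.
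\end{proof}

For tangent bundles we need one more ingredient. Let $\xi$ denote the tautological flat bundle of rank $n$ over the classifying space of any subgroup of $\GL_n^+(\RR)$.

\begin{lem}\label{lem:two}
If $m$ is sufficiently divisible, there are a closed, possibly disconnected $n$-manifold $Q$ and a map $f\colon Q\to B\Gamma$ such that $f_*[Q]=2\gamma$ and $TQ$ is stably isomorphic to $f^*\xi$.
\end{lem}

\begin{proof}
Consider $Y=B\SL_n(\QQ)\subseteq Y'=B\SL_{n+1}(\QQ)$. The tautological bundle $\xi'$ of $Y'$ restricts to $\xi\oplus\RR$. Hutchinson and Tao~\cite{HT} proved that, for a field $K$ of characteristic zero, $\hh_q(\SL_n(K),\ZZ)\to\hh_q(\SL_{n+1}(K),\ZZ)$ is bijective for $q<n$ and surjective for $q=n$. Thus $\hh_q(Y',Y;\ZZ)=0$ for $q\leq n$.

Conjugation by $\hat r$ extends to the inner automorphism of $\SL_{n+1}(\QQ)$ given by $\mathrm{diag}(\hat r,-1)$. By~\eqref{eq:gamma}, the class $2\gamma$ vanishes in $Y'$. Hence $2\gamma=\partial w$ for some $w\in\hh_{n+1}(Y',Y;\ZZ)$.

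The Thom spectrum of the virtual bundle $\RR^{n+1}-\xi'$ over the pair $(Y',Y)$ is connective, and its homology is $\hh_\bu(Y',Y;\ZZ)$. Its Hurewicz map is therefore bijective in degree $n+1$. By the Pontryagin--Thom construction, $w$ is represented by a compact manifold $(Z,\partial Z)\to(Y',Y)$ with $TZ$ stably isomorphic to the pull-back of $\xi'$.

Then $Q=\partial Z$ has the required properties over $Y$. Its holonomy is defined over $\ZZ[1/m]$ for some $m$. The equality $f_*[Q]=2\gamma$ holds in $\Gamma$ once $m$ is sufficiently divisible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
If $TM$ is flat, its real Pontryagin classes vanish. The signature is then zero and so $\chi(M)$ is even. The inequality is~\eqref{eq:MW}.

Conversely, let $j$ be even with $2^n|j|\leq s$. Endow $X=BW\times B\Gamma$ with the pull-back of $\xi$ from the second factor. Represent $y\oplus j\gamma$ by the manifold of Lemma~\ref{lem:s} together with $|j|/2$ suitably oriented copies of $Q$. The tangent bundle of this union is stably the pull-back of $\xi$. Lemma~\ref{lem:surgery}, (b) and Proposition~\ref{prop:max} give a closed manifold $M$ with $\|M\|=\max(s,2^n|j|)=s$. It carries a flat bundle $E$ of Euler number $j$ which is stably isomorphic to $TM$.

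We conclude as in~\cite{Smi}. The top Stiefel--Whitney classes of $E$ and $TM$ agree, so $\chi(M)$ is even. A connected sum with $S^2\times S^{n-2}$ or $S^1\times S^{n-1}$ changes $\chi(M)$ by $2$ or $-2$. It preserves the simplicial volume, which is additive under connected sums~\cite{Gro}. Both summands are stably parallelisable, so the pull-back of $E$ remains stably isomorphic to the tangent bundle. We can therefore assume $\chi(M)=j$.

The lifts of a stable oriented bundle over $M$ to $B\SO_n$ differ by elements of $\hh^n(M,\pi_n(\SO/\SO_n))\cong\ZZ$, and a generator changes the Euler number by $\pm2$. Hence $E\cong TM$.
\end{proof}

\section{Smaller holonomy groups}\label{sec:gap}

The proof of Theorem~\ref{thm:gap} rests on a formula for alternated cup products. Identify the alternating $p$-cochains on $\{0,\ldots,n\}$ with $\bigwedge^{p+1}\RR^{n+1}$, endowed with its Euclidean norm $|\cdot|$. The coboundary is the exterior product with $u=e_0+\cdots+e_n$. Let $\iota_k$ be the contraction with $e_k$, let $\iota=\sum_k\iota_k$, and write $[\omega]$ for the coefficient of $e_0\wedge\cdots\wedge e_n$ in $\omega$.

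\begin{lem}\label{lem:cup}
Let $a,b$ be alternating cocycles of even degrees $p,q$ with $p+q=n$, and set $\Theta=\Alt(a\cup b)(0,\ldots,n)$. Then
$$\Theta=\frac{p!\,q!}{(n+1)!}\,[a\wedge\iota b]=\frac{p!\,q!}{n!}\,[e_0\wedge\iota_0a\wedge\iota_0b],\qquad|\Theta|\leq\frac{p!\,q!\sqrt{n+1}}{(n+1)!}\,|a|\,|b|.$$
\end{lem}

\begin{proof}
Sorting the permutations by the vertex $k$ that the two factors share gives
$$\Theta=\frac{p!\,q!}{(n+1)!}\sum_k[e_k\wedge\iota_ka\wedge\iota_kb].$$
Here $e_k$ can be replaced by $u$, since $\iota_ka\wedge\iota_kb$ is a multiple of the product of all $e_i$ with $i\neq k$. Contracting $u\wedge a=0$ yields $u\wedge\iota_ka=a$, and likewise for $b$. The $k$-th term is thus $[a\wedge\iota_kb]=[u\wedge\iota_0a\wedge\iota_kb]=[\iota_0a\wedge b]$, which does not depend on $k$. This proves both equalities. Finally, $u\wedge b=0$ implies $|\iota b|^2=(n+1)|b|^2$, and the Cauchy--Schwarz inequality gives the estimate.
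\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}, case (1)]
By~(c) we can assume that $\Lambda$ preserves an oriented subspace of dimension $p$, where $0<p<n$. Then $\eu|_\Lambda$ is the cup product of the Euler classes of flat bundles of ranks $p$ and $q=n-p$. It vanishes if $p$ is odd. Otherwise, by~(d), it is represented by $\pm2^{-n}\Alt(a\cup b)$, where $a$ and $b$ are alternating cocycles bounded by one. We fix an $(n+1)$-tuple and show that $|\Theta|\leq2/3$.

If $p,q\geq4$, insert $|a|^2\leq\binom{n+1}{p+1}$ and $|b|^2\leq\binom{n+1}{q+1}$ in Lemma~\ref{lem:cup}:
$$\Theta^2\leq\frac{n+1}{(p+1)(q+1)}<\frac1{p+1}+\frac1{q+1}\leq\frac25<\frac49.$$

In the remaining case we can assume $q=2$ and take for $b$ the orientation cocycle $\ori$ of the projective line. Suppose first that the $n+1$ points on this circle are distinct. For each $1\leq d\leq n/2$ there are $n+1$ pairs $\{i,j\}$ at cyclic distance $d$, and for these $|\sum_k\ori(k,i,j)|=n+1-2d$. The $\ell^1$-norm of $\iota b$ is therefore $(n+1)n^2/4$. If some points coincide, $b$ is the average of the cocycles obtained by breaking the ties in all possible ways, so this value remains an upper bound. By Lemma~\ref{lem:cup},
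\[|\Theta|\leq\frac{2\,(n-2)!}{(n+1)!}\cdot\frac{(n+1)n^2}{4}=\frac{n}{2(n-1)}\leq\frac23.\qedhere\]
\end{proof}

\begin{prop}\label{prop:sp}
The restriction of $\eu$ to $\Symp_4(\RR)$ has norm $1/24$.
\end{prop}

\begin{proof}
The bundle over $\Sigma\times\Sigma$ from Section~\ref{sec:one} is symplectic and has Euler number one. Since $\|\Sigma\times\Sigma\|=24$ by~\cite{Buc}, the norm is at least $1/24$.

A symplectic bundle of rank four has Chern classes $c_1,c_2$, with $\eu=\pm c_2$. For a flat bundle, the real Pontryagin class $c_1^2-2c_2$ vanishes. Let $\tau$ be the Maslov index on triples in the Lagrangian Grassmannian $\mathcal L$; see~\cite[\S1.5]{LV}. It is a bounded, invariant, alternating Borel cocycle. On a pairwise transverse triple it is the signature of a non-degenerate form on a plane, and hence lies in $\{0,\pm2\}$.

The class of $\tau$ is a multiple of $c_1$, which spans the continuous cohomology in degree two. On $\SL_2(\RR)\times\{1\}$ it restricts to the class of $\pm\ori$, so the multiple is $\pm4c_1$. Setting $b=\tau/2$, we conclude that $\eu$ is represented by $\pm\frac18\Theta$, where $\Theta=\Alt(b\cup b)$.

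We claim that $|\Theta|\leq1/3$ on five pairwise transverse Lagrangians. The ten values $b_{ijk}$ lie in $\{0,\pm1\}$, and Lemma~\ref{lem:cup} gives
$$3\Theta=b_{012}b_{034}-b_{013}b_{024}+b_{014}b_{023}\in\ZZ,\qquad|3\Theta|\leq\frac{\sqrt5}{10}\,|b|^2.$$
If no $b_{ijk}$ vanishes, then $3\Theta$ is odd and $|3\Theta|\leq\sqrt5<3$. If one of them vanishes, the cocycle relation modulo two forces a second one to vanish. Then $|b|^2\leq8$ and $|3\Theta|<2$. This proves the claim.

Integration extends $\Theta$ to an invariant cocycle on the set of probability measures on $\mathcal L$. By~(a), we obtain the same class whether the base point is a Dirac mass or a smooth measure. For translates of a smooth measure, almost every $5$-tuple is pairwise transverse. The resulting cocycle on $\Symp_4(\RR)$ is thus bounded by $1/3$, and the norm of $\eu$ is at most $1/24$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}, case (2)]
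Let $H$ be the identity component, as a Lie group, of the Zariski closure of $\Lambda$. By~(c) we can assume $\Lambda<H$, and by case~(1) that $H$ is irreducible. If $H$ is not absolutely irreducible, it commutes with a complex structure. Then $\eu|_\Lambda=0$, because flat complex bundles have trivial real Chern classes.

Otherwise $H$ is reductive with scalar centre. The complexification of its derived Lie algebra is a proper irreducible subalgebra of $\mathfrak{sl}_4$, and hence is $\mathfrak{sl}_2$, $\mathfrak{so}_4$ or $\mathfrak{sp}_4$. Each of these preserves a non-degenerate symmetric or alternating form. The form is unique up to a scalar and can therefore be taken real.

The homomorphism $g\mapsto(\det g)^{-1/4}g$ does not change the Euler class. It sends $H$ into a conjugate of $\SO(p,q)$ or of $\Symp_4(\RR)$. In the first case the Euler class is given by the Pfaffian, an invariant polynomial, and it vanishes on flat bundles by Chern--Weil theory. In the second case Proposition~\ref{prop:sp} applies.
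\end{proof}

\end{document}
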